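\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\Sc}{\operatorname{Scal}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Sign-changing solutions of the Yamabe equation]{Sign-changing solutions of the Yamabe equation on every closed manifold of positive type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Yamabe equation
\[
-\Delta_gu+\tfrac{n-2}{4(n-1)}\Sc_g u=|u|^{\frac4{n-2}}u
\]
has a sign-changing solution on every closed manifold of dimension $n\ge3$ with positive Yamabe invariant. There are infinitely many when $3\le n\le9$. No symmetry, nondegeneracy or topological assumption is made. The proof rests on a spectral gap for multi-bubble configurations that is uniform in the number of bubbles, and on a dilation identity that confines a min-max deformation to a neighborhood of these configurations.
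\end{abstract}
\maketitle

\section{Motivation and main results}
We study sign-changing solutions of
\begin{equation}\label{eq}
-\Delta_gu+hu=|u|^{p-1}u\quad\text{in }M,\qquad p=\frac{n+2}{n-2},
\end{equation}
where $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n\ge3$, $h$ is smooth, and $L=-\Delta_g+h$ is coercive. Our main concern is the Yamabe equation
\begin{equation}\label{Yam}
h=c_n\Sc_g,\qquad c_n=\frac{n-2}{4(n-1)},
\end{equation}
for which coercivity means that the Yamabe invariant is positive.

We begin with positive solutions. By the work of Aubin \cite{Au} and Schoen \cite{Sch} (see \cite{LP}), the Yamabe equation has a positive solution of least energy. Chen and Ma \cite{CM} recently showed that \eqref{eq} has a positive solution for every smooth coercive potential, as conjectured by Bahri and Brezis.

Much less is known about sign-changing solutions. On the round sphere, Ding \cite{Di} found infinitely many by using symmetry. Del Pino, Musso, Pacard and Pistoia \cite{DMPP} constructed others by surrounding one bubble with a ring of bubbles of the opposite sign; see \cite{GLPY} for an analogue in an annulus. Further results require an isometry group, a product structure or an isoparametric function \cite{HV,Pe,CF,FP}. V\'etois \cite{Ve} obtained multiple solutions when $h<c_n\Sc_g$.

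For general metrics, the main result is due to Ammann and Humbert \cite{AH}: the Yamabe equation has a sign-changing solution if $n\ge11$ and $g$ is not locally conformally flat. They obtain it by minimizing the second conformal eigenvalue. Premoselli and V\'etois \cite{PV1,PV2} analyzed the loss of compactness at that level and showed that, for $3\le n\le10$, the minimum is not attained for metrics close to the round one. So minimization cannot treat the remaining dimensions. As far as we know, the existence of even one sign-changing solution on a general manifold of dimension $3\le n\le10$ has been open.

We approach this question through the spectral analysis of multi-bubble configurations by Yang and Zhao \cite{YZ}. For a fixed number of bubbles at distinct points, with arbitrary scales, they show that the linearized spectrum splits into copies of the one-bubble spectrum. They also show that the dilation modes are decided by the positivity of the Green interactions together with the term that breaks scale invariance. We develop both ideas for an unbounded number of bubbles. Here the scale invariance is broken by a Yamabe minimizer of the opposite sign.

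\subsection{Main results}
Let $m=(n-2)/2$ and
\[
U_\mu(y)=[n(n-2)]^{m/2}\Big(\frac{\mu}{\mu^2+|y|^2}\Big)^m,\qquad E=\frac1n\int_{\R^n}U_1^{p+1},\qquad \alpha_n=\int_{\R^n}U_1^p .
\]
Solutions of \eqref{eq} are the critical points of
\[
I(u)=\frac12\|u\|^2-\frac1{p+1}\int_M|u|^{p+1},\qquad \ip uv=\int_M(\nabla u\cdot\nabla v+huv).
\]
Let $c_0$ be the infimum of $I$ on the Nehari manifold $\{u\neq0:I'(u)u=0\}$, and let $\Y$ be the set of positive minimizers. If $c_0<E$, then $\Y$ is nonempty and compact in $C^2(M)$. For the Yamabe equation, $c_0<E$ unless $(M,g)$ is conformally the round sphere \cite{Au,Sch,LP}.

\begin{thm}\label{T1}
On every closed connected Riemannian manifold of dimension $n\ge3$ with positive Yamabe invariant, the Yamabe equation has a sign-changing solution.
\end{thm}

The main step is a multiplicity theorem. For $n=10$ put $\gamma=\frac{c_n}{24n}\int_{\R^n}|y|^2U_1^2$, and let $W_g$ be the Weyl tensor.

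\begin{thm}\label{T2}
Assume that $(M,g)$ has positive Yamabe invariant, is not conformally the round sphere, and satisfies one of the following conditions:
\begin{enumerate}
\item[(i)] $3\le n\le9$;
\item[(ii)] $g$ is locally conformally flat;
\item[(iii)] $n=10$ and $\alpha_nb>\gamma|W_g|^2$ on $M$ for every $b\in\Y$.
\end{enumerate}
Then the Yamabe equation has sign-changing solutions $u_j$ with $\|u_j\|_\infty\to\infty$ and
\[
I(u_j)=c_0+l_jE+\delta_j,\qquad l_j\in\{1,2,\dots\},\qquad 0<\delta_j\to0 .
\]
Up to an error tending to zero in $H^1(M)$, $u_j$ is a sum of $l_j$ positive bubbles minus an element of $\Y$.
\end{thm}

With Ding's theorem for the sphere, this gives infinitely many sign-changing solutions in every positive conformal class of dimension at most nine. The same proof applies to general potentials in low dimensions.

\begin{thm}\label{T3}
Let $3\le n\le5$, let $L$ be coercive and assume $c_0<E$. Then the conclusion of Theorem \ref{T2} holds for \eqref{eq}.
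\end{thm}

\begin{Rem}
For $n\ge10$, outside cases (ii) and (iii), Theorem \ref{T1} gives only one pair of solutions, and for $n\ge11$ this is the theorem of \cite{AH}. We do not prove that $l_j\to\infty$, and we do not treat nonpositive Yamabe invariant.
\end{Rem}

There are three main difficulties.

\medskip\noindent\textbf{(1) The number of bubbles is unbounded.}
The min-max uses $k$ bubbles with $k\to\infty$, and their centers may collide. We therefore need the coercivity estimate of \cite[Section~3]{YZ} (see also \cite{FG}) with constants independent of $k$ and of the positions. We obtain it from a partition of unity built from two superharmonic functions.

\medskip\noindent\textbf{(2) The deformation must be confined.}
The energies of sign-changing bubbles are not quantized, so a global Palais--Smale argument gives no information. We keep the deformation near sums of positive bubbles by means of a dilation identity. Long towers of bubbles are the obstacle to this identity. We exclude them by using the convexity of the nonlinearity.

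\medskip\noindent\textbf{(3) There is no symmetry.}
We replace the ring of \cite{DMPP} by all configurations lying on a fiber of a map $M\to\R^{n-1}$, and detect them by a count modulo two. Such families were used for positive solutions by Chen and Ma \cite{CM}, in the tradition of Bahri and Coron \cite{BC}. The count is the Borsuk--Ulam argument behind Gromov's waist theorem \cite{Gr}.

\subsection{Structure of the paper}
Section \ref{s2} collects the one-bubble estimates. Section \ref{s3} proves the uniform spectral gap and performs the reduction. Section \ref{s4} treats the dilation identity. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{s5}, and Theorem \ref{T1} in Section \ref{s6}.

\subsection{Notations}
We write $f(s)=|s|^{p-1}s$ and $u^\pm=\max(\pm u,0)$. Orthogonality refers to $\ip\cdot\cdot$. The constants in $\lesssim$, $\approx$ and $O(\cdot)$ never depend on the number of bubbles, unless they are written $C_k$.

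\section{Preliminaries}\label{s2}
A conformal change by the first eigenfunction of $L$ preserves all hypotheses and makes $h>0$. We assume $h>0$ from now on. The Green function of $L$ satisfies $G(x,y)\approx d(x,y)^{2-n}$.

\subsection{Bubbles}
We use metrics $g_x=\Lambda_x^{4/(n-2)}g$ that depend smoothly on $x\in M$, with $\Lambda_x(x)=1$. In the setting of Theorem \ref{T3}, take $\Lambda_x=1$. In case (ii), take $g_x$ flat near $x$. Otherwise take conformal normal coordinates \cite[Theorem~5.1]{LP} (see also \cite{EPV}). With $r=d_{g_x}(x,\cdot)$, these satisfy
\begin{equation}\label{cnc}
\det g_x=1+O(r^{10}),\qquad \Sc_{g_x}=O(r^2),\qquad \Delta\Sc_{g_x}(x)=-\tfrac16|W_g(x)|^2 .
\end{equation}
Fix a cutoff $\chi$, equal to $1$ near $0$, with small support and with $\chi^p$ smooth. Set
\[
V=\Lambda_x\chi(r)U_\mu(r),\qquad \varphi=\varphi_{x,\mu}=L^{-1}(V^p),\qquad t=\mu^m,\qquad\rho=\mu+d(x,\cdot).
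\]
Let $Z_0=\mu\partial_\mu\varphi$, and let $Z_a=\mu\partial_{x^a}\varphi$ for $1\le a\le n$, in an orthonormal frame. The bounds on $G$ give, for small scales,
\begin{equation}\label{basic}
\begin{gathered}
\varphi\approx t\rho^{2-n},\qquad |LZ_a|\lesssim\varphi^p,\qquad|Z_a|\lesssim\varphi,\\
\varepsilon_{ij}:=\ip{\varphi_i}{\varphi_j}\approx\int\varphi_i^p\varphi_j\approx\frac{t_it_j}{(\mu_i+\mu_j+d(x_i,x_j))^{n-2}} .
\end{gathered}
\end{equation}
As $\mu\to0$, the Gram matrix of $\varphi,Z_0,\dots,Z_n$ tends to an invertible diagonal matrix. The derivatives $\mu\partial_\mu Z_a$ and $\mu\partial_xZ_a$ are bounded in $H^1$.

Put $\beta=m+\frac14$ and $\mathfrak w=0$ in cases (i), (ii) and in Theorem \ref{T3}. In the remaining ten-dimensional case put $\beta=m=4$ and $\mathfrak w=\gamma|W_g|^2$. Always $\frac34\le\beta<n-2$.

\begin{lem}\label{one}
Let $\omega=\rho^\beta\varphi^p$. As $\mu\to0$, uniformly in $x$,
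\begin{gather}
|V^p-\varphi^p|+|LZ_0-p\varphi^{p-1}Z_0|\lesssim\omega,\qquad L^{-1}\omega\lesssim\mu^{1/2}\varphi,\qquad\|\omega\|_{\frac{2n}{n+2}}+\int\omega\varphi\lesssim t,\label{om}\\
Z_0=m\varphi+O\big((\mu^2\rho^{-2}+\mu^{1/2})\varphi\big),\label{Z0}\\
I(\varphi)=E-\mathfrak w(x)t+o(t),\qquad I'(\varphi)Z_0=-m\mathfrak w(x)t+o(t).\label{self}
\end{gather}
For $n=10$ the remainder in $I(\varphi)$ is $O(\mu^6)$.
\end{lem}
\begin{proof}
Let $\mathfrak r=LV-V^p$ and $D=\mu\partial_\mu$. By conformal covariance and \eqref{cnc}, $\mathfrak r=O(t\rho^{4-n})$. In case (ii), $\mathfrak r=O(t)$, and in Theorem \ref{T3}, $\mathfrak r=O(t\rho^{2-n})$. Since $(D-m)U_\mu=-2m\mu^2(\mu^2+r^2)^{-1}U_\mu$, in all cases
\[
|\mathfrak r|\lesssim t\rho^{\beta-n},\qquad|(D-m)\mathfrak r|\lesssim\mu^2\rho^{-2}\,t\rho^{\beta-n}.
\]
Hence $H=\varphi-V=-L^{-1}\mathfrak r$ satisfies $|H|+|DH|\lesssim\rho^\beta\varphi$ and $|(D-m)H|\lesssim\mu^{1/2}\varphi$. This gives \eqref{Z0} and the first bound in \eqref{om}. The other bounds follow by integrating $\omega\approx\mu^{m+2}\rho^{\beta-n-2}$.

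Taylor expansion in $H$ gives
\[
I(\varphi)=\frac1n\int V^{p+1}+\frac12\int V\mathfrak r+O(\varrho),\qquad I'(\varphi)Z_0=\int DV\,\mathfrak r+O(\varrho),
\]
where $\varrho=\int(\rho^{2\beta}\varphi^{p+1}+\rho^\beta\varphi|\mathfrak r|)\lesssim t^2|\log\mu|$. The first integral is $E+o(t)$, and $\int\varphi|\mathfrak r|\lesssim\mu^\beta$. This proves \eqref{self} when $\beta>m$.

For $n=10$, the first integral is $E+O(\mu^{10})$, and $\int V\mathfrak r=c_n\int\Sc_{g_x}\chi^2U_\mu^2\,dy+O(t^2)$. Expand $\Sc_{g_x}$ at $x$. By \eqref{cnc}, the quadratic term contributes $-2\mathfrak w\mu^4$. The cubic term is odd, and the rest contributes $O(\mu^6)$. The integral of $DV\mathfrak r$ is computed in the same way.
\end{proof}

The nondegeneracy of $U_1$ \cite{BE} and a rescaling argument give, for small $\mu$ and all $z\in H^1(M)$,
\begin{equation}\label{gap1}
\|z\|^2-p\int\varphi^{p-1}z^2\ge c\|z\|^2-C\ip z\varphi^2-C\sum_a\ip z{Z_a}^2 .
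\end{equation}
They also show that $L-p\varphi^{p-1}$ is uniformly invertible on $\{Z_0,\dots,Z_n\}^\perp$. We need an $L^1$ form of this fact.

\begin{lem}\label{L1}
If $Lz-p\varphi^{p-1}z=q$, then $\displaystyle\int\varphi^p|z|\lesssim\int\varphi|q|+\sum_a|\ip z{Z_a}|$.
\end{lem}
\begin{proof}
Solve $L\psi-p\varphi^{p-1}\psi=\varphi^p\operatorname{sign}z+\sum_as_aLZ_a$ with $\psi\perp Z_a$ and $\|\psi\|+|s|\lesssim1$. Local elliptic estimates give $|\psi|\le C_\Lambda\varphi$ on $\{\rho\le\Lambda\mu\}$. Since $L^{-1}(\varphi^p\mathbf1_{\rho>\Lambda\mu})\lesssim\Lambda^{-2}\varphi$, Green's formula gives
\[
\sup\frac{|\psi|}{\varphi}\le C_\Lambda+C\Lambda^{-2}\sup\frac{|\psi|}{\varphi}.
\]
For $\Lambda$ large we get $|\psi|\lesssim\varphi$. Now test the equation of $z$ with $\psi$.
\end{proof}

\subsection{A manifold containing the minimizers}
The minimizers may be degenerate and need not be isolated. Let $K$ be the span of the first eigenfunctions of $L$. Its dimension is large and is fixed in Proposition \ref{spec}. In particular, $I''(b)$ is coercive on $K^\perp$ for $b\in\Y$.

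Put $X_b=\R b+K^\perp$. For $b\in\Y$ we have $I''(b)(b,b)<0$, so $I''(b)$ is nondegenerate on $X_b$. By the implicit function theorem, the set
\[
\B=\{b\text{ close to $\Y$ in }C^{2,\alpha}(M):\ I'(b)=0\text{ on }X_b\}
\]
is a finite-dimensional manifold, locally parametrized by the direction of the projection of $b$ on $K$. Thus $T_b\B$ is a complement of $X_b$. The manifold is analytic because $b>0$.

Each $b\in\B$ lies on the Nehari manifold. Therefore
\[
\Gamma(b):=I(b)-c_0\ge0,
\]
with equality exactly on $\Y$. After shrinking $\B$, small sublevels of $\Gamma$ are compact, $b\approx1$, $Lb\approx1$, and $Lb-b^p\to0$ uniformly as $\Gamma(b)\to0$. The gradient inequality of \L ojasiewicz \cite{Lo} shows that $\Gamma$ has no small positive critical value.

\section{A uniform spectral gap and the reduced energy}\label{s3}
Let $b\in\B$ and $\xi=(x_i,\mu_i)_{1\le i\le l}$, with $l\ge0$ arbitrary. We set
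\begin{gather*}
\sigma=\sum_{i=1}^l\varphi_i,\qquad v=\sigma-b,\qquad Z=\sum_{i=1}^lZ_{i0},\qquad e_i=t_i+\sum_{j\ne i}\varepsilon_{ij},\\
S=\sum_it_i,\qquad B=\sum_{i\ne j}\varepsilon_{ij},\qquad T=S+B,\qquad A=\sum_i\big(\alpha_nb(x_i)-\mathfrak w(x_i)\big)t_i .
\end{gather*}
We work in the region $T+\Gamma(b)<\epsilon$, where $\epsilon$ is small and independent of $l$. The symbol $o(1)$ denotes a quantity tending to zero with $T+\Gamma(b)$, uniformly in $l$. Under the hypotheses of Theorems \ref{T2} and \ref{T3},
\begin{equation}\label{AS}
A\approx S .
\end{equation}
This is used only in Proposition \ref{key} and in Section \ref{s5}.

\subsection{The overlap of the bubbles}
Write $\varphi_0=b$ and define
\[
\Phi=\sum_{i\ge0}\varphi_i,\qquad\varphi_*=\max_{i\ge0}\varphi_i,\qquad R=\Phi-\varphi_*=\min_{i\ge0}(\Phi-\varphi_i).
\]
Both $\Phi$ and $R$ are supersolutions for $L$. Partition $M$ into sets $M_i$ on which $\varphi_*=\varphi_i$.

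\begin{lem}\label{over}
Let $q=\min(p,2)$. Then, for all $z\in H^1(M)$,
\begin{gather}
\|R\|^2+\int\Phi^pR\lesssim T,\qquad\int\Phi^{p+1-q}R^q=o(T),\qquad\|\Phi^{p-1}R\|_{\frac{2n}{n+2}}\lesssim T^{1-\frac1{2p}},\label{R}\\
\int\big(\Phi^{p-1}+|\nabla\log\Phi|^2+|\nabla\log R|^2\big)z^2\lesssim\|z\|^2 .\label{hardy}
\end{gather}
The term with $\log R$ is omitted if $l=0$.
\end{lem}
\begin{proof}
Since $h>0$ and $L\varphi_i\ge0$,
\[
\|\varphi_*\|^2\le\sum_{i\ge0}\|\varphi_i\|^2\le\sum_{i\ge0}\int\varphi_*L\varphi_i=\ip\Phi{\varphi_*}.
\]
Hence $\|R\|^2\le\|\Phi\|^2-\sum_{i\ge0}\|\varphi_i\|^2\lesssim T$. Next, $\int\varphi_*^pR\le\sum_{i\ne j}\int\varphi_i^p\varphi_j\lesssim T$, and $\int R^{p+1}\lesssim T^{(p+1)/2}$. This proves the first bound in \eqref{R}. The other two follow from H\"older's inequality between $\Phi^pR$ and $R^{p+1}$.

If $s>0$ and $Ls\ge0$, testing with $z^2/s$ gives $\int(Ls/s+|\nabla\log s|^2)z^2\lesssim\|z\|^2$. Apply this to $\Phi$ and $R$. Finally, $L\Phi\gtrsim\varphi_*^p$, so $\Phi^{p-1}\lesssim L\Phi/\Phi+R^{p-1}$, and $R^{p-1}$ is small in $L^{n/2}$.
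\end{proof}

\subsection{The spectral gap}
Let
\[
W=\{w\in X_b:\ w\perp Z_{ia}\text{ for }1\le i\le l,\ 0\le a\le n\}.
\]
By \eqref{basic}, the Gram matrix of all the $\varphi_i$ and $Z_{ia}$ is $o(1)$-close in operator norm to a uniformly invertible diagonal matrix. Their products with a unit vector of $K+\R b$ are $O(t_i)$.

\begin{Prop}\label{spec}
If $\dim K$ is large and $\epsilon$ is small, then $I''(v)$ is invertible on $W$, uniformly in $l$, $b$ and $\xi$.
\end{Prop}
\begin{proof}
Assume $l\ge1$, the case $l=0$ being clear. We first prove coercivity on
\[
W_+=\{w\in K^\perp:\ w\perp\varphi_i,\ w\perp Z_{ia}\text{ for all }i\ge1\text{ and }a\}.
\]
Fix $\Lambda$ large. Let $\vartheta$ be the piecewise linear function of $\log(\Phi/R)$ that equals $0$ below $\Lambda$ and $\pi/2$ above $2\Lambda$. Put $\chi_i=\mathbf1_{M_i}\sin\vartheta$ for $i\ge0$, and $\chi_*=\cos\vartheta$. Where $\vartheta>0$, a single $\varphi_i$ exceeds $(1-e^{-\Lambda})\Phi$. So the $\chi_i$ are Lipschitz and have disjoint supports. The IMS localization formula and \eqref{hardy} give
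\[
\|w\|^2=\sum_{i\ge0}\|\chi_iw\|^2+\|\chi_*w\|^2+O(\Lambda^{-2})\|w\|^2 .
\]
We bound the potential $|v|^{p-1}\le\Phi^{p-1}$ on each piece.
\begin{itemize}
\item Where $\chi_*>0$, it is at most $C_\Lambda R^{p-1}$, which is $o(1)$ in $L^{n/2}$.
\item Where $\chi_0>0$, it is bounded independently of $\Lambda$ and $K$.
\item Where $\chi_i>0$ with $i\ge1$, it is at most $(1+Ce^{-\Lambda})\varphi_i^{p-1}$.
\end{itemize}
Apply \eqref{gap1} to each $\chi_iw$ with $i\ge1$. Since $w\in W_+$ and $\varphi_i\le C_\Lambda R$ where $\chi_i<1$,
\[
\sum_{i\ge1}\Big(|\ip{\chi_iw}{\varphi_i}|+\sum_a|\ip{\chi_iw}{Z_{ia}}|\Big)\lesssim\int\sum_{i\ge1}\varphi_i^p(1-\chi_i)|w|\le C_\Lambda\int R^p|w|=o(\|w\|).
\]
Therefore
\[
I''(v)(w,w)\ge\big(c-C\Lambda^{-2}-Ce^{-\Lambda}-o(1)\big)\|w\|^2-C\int w^2 .
\]
Fix $\Lambda$, and then take $\dim K$ so large that the last term is absorbed on $K^\perp$. This proves coercivity on $W_+$.

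Now let $w=\sum_{i\ge0}s_i\varphi_i$, so that $\|w\|\approx|s|$. On each $M_i$,
\[
\Big|f'(v)w-p\sum_{j\ge0}s_j\varphi_j^p\Big|\lesssim|s|\,\Phi^{p-1}R .
\]
By \eqref{om} and \eqref{R}, $I''(v)(w,w)=-(p-1+o(1))\|w\|^2$. The near orthogonality noted above allows us to move $w$ into $W$ by a linear correction of size $o(|s|)$. We obtain a subspace $W_-\subset W$ of dimension $l+1$ on which $I''(v)\le-c$.

Since $W_+$ has codimension $l+1$ in $W$, we have $W=W_+\oplus W_-$. The identity
\[
I''(v)(w_++w_-,w_+-w_-)=I''(v)(w_+,w_+)-I''(v)(w_-,w_-)
\]
gives the uniform bound on the inverse.
\end{proof}

\subsection{The reduced energy}
Let
\[
\mathcal T=\sum_{i\ne j}\int\mu_i^2\rho_i^{-2}\varphi_i\varphi_j^p .
\]

\begin{Prop}\label{red}
There is a unique $w=w(b,\xi)$ in a fixed small ball of $W$ such that $u=v+w$ satisfies $I'(u)=0$ on $W$. It is of class $C^1$ in $(b,\xi)$, and $\|w\|\lesssim T^{1-\frac1{2p}}$. The function $\Psi(b,\xi)=I(u)-c_0-lE$ satisfies
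\begin{align}
\Psi&=\Gamma(b)+A-\tfrac12B+o(T),\label{en}\\
I'(u)Z&=m(A-B)+o(T)+O(\mathcal T).\label{dil}
\end{align}
\end{Prop}
\begin{proof}
Put $Q=f(v)-\sum_{i\ge1}\varphi_i^p+b^p$. Then $|Q|\lesssim\Phi^{p-1}R$ and
\begin{equation}\label{res}
I'(v)=-I'(b)+\sum_{i\ge1}(V_i^p-\varphi_i^p)-Q .
\end{equation}
Since $I'(b)=0$ on $W$, the norm of $I'(v)$ on $W$ is $O(T^{1-1/(2p)})$. For every $\delta>0$ we have $|f'(v+w)-f'(v)|\le\delta\Phi^{p-1}+C_\delta|w|^{p-1}$. By \eqref{hardy}, $I''(v+w)-I''(v)$ is uniformly small when $\|w\|$ is small. Proposition \ref{spec} and the contraction principle give $w$. In particular, $\|w\|^2=o(T)$ and $I(u)=I(v)+o(T)$.

Let $s_0=-1$ and $s_i=1$ for $i\ge1$. Expanding around the largest term on each $M_i$ gives
\[
\frac{|v|^{p+1}}{p+1}=\sum_{i\ge0}\frac{\varphi_i^{p+1}}{p+1}+\sum_{i\ne j}s_is_j\varphi_i^p\varphi_j+O(\Phi^{p+1-q}R^q).
\]
By \eqref{R}, it follows that
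\[
I(v)=I(b)-I'(b)\sigma+\sum_{i\ge1}\Big(I(\varphi_i)+\int\varphi_i^pb\Big)+\frac B2-\sum_{\substack{i\ne j\\i,j\ge1}}\int\varphi_i^p\varphi_j+o(T).
\]
Here $I'(b)\sigma=o(S)$. By \eqref{om}, $\int\varphi_i^p\varphi_j=(1+o(1))\varepsilon_{ij}$ and $\int\varphi_i^pb=(\alpha_nb(x_i)+o(1))t_i$. With \eqref{self}, this proves \eqref{en}.

The same expansion gives
\[
QZ=\sum_{i\ge1}p\varphi_i^{p-1}Z_{i0}(v-\varphi_i)+O(\Phi^{p+1-q}R^q).
\]
Test \eqref{res} with $Z$ and use \eqref{om}. We obtain
\[
I'(v)Z=\sum_i\big(I'(\varphi_i)Z_{i0}+\ip{Z_{i0}}b\big)-\sum_{i\ne j}\ip{Z_{i0}}{\varphi_j}+o(T).
\]
We have $\ip{Z_{i0}}b=(m\alpha_nb(x_i)+o(1))t_i$. By \eqref{Z0} and \eqref{self}, $I'(v)Z$ has the expansion \eqref{dil}.

It remains to compare $I'(u)Z$ with $I'(v)Z$. We have
\begin{align*}
|LZ-f'(v)Z|&\lesssim\sum_i\omega_i+\Phi^{p-1}R,\\
|f(u)-f(v)-f'(v)w|\,|Z|&\lesssim\Phi^{p-1}w^2+(R+|w|)|w|^p .
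\end{align*}
For the second bound when $p<2$, use that either $|v|\ge\Phi/2$ or $\Phi\le4R$. By Lemma \ref{over} and $\|w\|^2=o(T)$, both contributions are $o(T)$.
\end{proof}

By construction,
\begin{equation}\label{mult}
Lu=f(u)+\sum_{i,a}c_{ia}LZ_{ia}+L\zeta,\qquad \zeta\in X_b^\perp\subset K,\qquad\max_i|c_i|+\|\zeta\|=o(1).
\end{equation}
Let $\partial_{j0}=\mu_j\partial_{\mu_j}$ and $\partial_{ja}=\mu_j\partial_{x_j^a}$. Differentiating the constraints on $w$ gives
\begin{equation}\label{der}
\partial_{ja}\Psi=I'(u)Z_{ja}-\sum_{a'}c_{ja'}\ip{\partial_{ja}Z_{ja'}}w=I'(u)Z_{ja}+O(\|w\||c_j|).
\end{equation}
Inserting \eqref{mult} and inverting the $j$th block of the Gram matrix, we find
\begin{equation}\label{cj}
|c_j|\lesssim|\partial_j\Psi|+\|\zeta\|t_j+\sum_{i\ne j}\varepsilon_{ij}|c_i| .
\end{equation}
Since $T_b\B$ is a complement of $X_b$, differentiation in $b$ gives similarly $\|\zeta\|\lesssim|\partial_b\Psi|+S\max_i|c_i|$. Consequently,
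\begin{equation}\label{crit}
\max_i|c_i|+\|\zeta\|\lesssim|\partial_b\Psi|+\max_j|\partial_j\Psi| .
\end{equation}
In particular, critical points of $\Psi$ give solutions of \eqref{eq}.

\section{The dilation identity}\label{s4}
The goal of this section is the following estimate. It says that a configuration which is nearly critical in $\xi$ has a definite energy excess.

\begin{Prop}\label{key}
Assume \eqref{AS}. There are $\kappa_0,c_1,\epsilon>0$, independent of $l$, such that if $T+\Gamma(b)<\epsilon$ and
\begin{equation}\label{near}
|\partial_j\Psi|\le\kappa_0t_j\qquad\text{for }1\le j\le l,
\end{equation}
then $\Psi\ge c_1(S+\Gamma(b))$.
\end{Prop}

To use \eqref{dil} we must show that $\mathcal T$ is small compared with $T$. We assume \eqref{near} with $\kappa_0\le1$ throughout the section. By \eqref{cj},
\begin{equation}\label{cj2}
|c_j|\lesssim t_j+o(1)e_j .
\end{equation}

Fix a small $\gamma_0>0$ and let
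\[
C_i=\{y\in B(x_i,\mu_i):\ \Phi-\varphi_i+|w|\le\gamma_0\varphi_i\}.
\]
These sets are disjoint, and $u\approx\varphi_i\approx\mu_i^{-m}$ on $C_i$. The mean of $\mu_i^m(\Phi-\varphi_i+|w|)$ over $B(x_i,\mu_i)$ is $O(e_i+\|w\|)$. Hence $|C_i|\gtrsim\mu_i^n$.

\begin{lem}\label{below}
We have $u\ge-C$ on $M$.
\end{lem}
\begin{proof}
Integration over the sets $C_i$ gives $L^{-1}((u^+)^p)\gtrsim\sigma$, while $|\sum c_{ia}Z_{ia}|\le o(1)\sigma$. By \eqref{mult},
\[
u^-\le y:=L^{-1}((u^-)^p)+1 .
\]
Thus $Ly\le(u^-)^{p-1}y+C$. Since $u^-\le b+|w|$, the function $y$ is bounded in $H^1$, and $(u^-)^{p-1}$ is the sum of a bounded function and a function small in $L^{n/2}$. The iteration of Brezis and Kato \cite{BK} bounds $y$ in $L^s$ for a large fixed $s$. Elliptic regularity then bounds it in $L^\infty$.
\end{proof}

We call the bubble $j$ \emph{$\Lambda$-isolated} if
\[
\mu_i+d(x_i,x_j)\ge2\Lambda\mu_j\qquad\text{for all }i\ne j .
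\]
In that case each $\varphi_i$, $i\ne j$, is comparable to the constant $\varepsilon_{ij}\mu_j^{-m}$ on $B(x_j,\Lambda\mu_j)$. By \eqref{Z0}, we can fix $\Lambda_0$ so that $Z_{j0}\ge\frac m2\varphi_j$ outside $B(x_j,\Lambda_0\mu_j/2)$.

\begin{lem}\label{iso}
If the bubble $j$ is $\Lambda_0$-isolated, then $e_j\lesssim t_j$.
\end{lem}
\begin{proof}
We drop the index $j$ from $\varphi$, $V$, $Z_0$, $\omega$, $\mu$, $t$ and $e$. The function $z=u-\varphi$ satisfies
\begin{equation}\label{zeq}
Lz-p\varphi^{p-1}z=P+r,
\end{equation}
where
\[
P=f(u)-\varphi^p-p\varphi^{p-1}z,\qquad r=\varphi^p-V^p+\sum_{i,a}c_{ia}LZ_{ia}+L\zeta .
\]
By \eqref{om} and \eqref{cj2}, $\int\varphi|r|\lesssim t+o(e)$. By convexity, $P\ge0$ where $u\ge0$. Elsewhere $P\ge-(u^-)^p$. So Lemma \ref{below} gives $P\ge-C$.

Let $X=\int\varphi|P|$ and $N=\int\varphi^p|z|$. On $C_i$, $i\ne j$, we have $P\gtrsim\varphi_i^p$ if $\gamma_0$ is small. Hence \eqref{basic} gives
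\begin{equation}\label{eX}
e\lesssim t+X .
\end{equation}
Since $w\perp Z_{ja}$, we have $\ip z{Z_{ja}}=O(e)$. Lemma \ref{L1} and \eqref{eX} give
\begin{equation}\label{NX}
N\lesssim t+X .
\end{equation}
Also $N\lesssim e+\|w\|=o(1)$.

Consider $\hat z=\mu^mz(\exp_{x_j}(\mu\,\cdot))$ on the ball of radius $\Lambda_0$. By isolation, $\hat z$ is small in $L^{p+1}$ there, and $\mu^{m+2}|r|\lesssim e$. Equation \eqref{zeq} is a linear equation for $\hat z$, with potential $O(1+|\hat z|^{p-1})$ and source $O(e)$. The Brezis--Kato iteration and the local maximum estimate give $|\hat z|\lesssim N+e$ on the ball of radius $\Lambda_0/2$. Therefore
\begin{equation}\label{core}
\int_{B(x_j,\Lambda_0\mu/2)}\varphi|P|\lesssim(N+e)^2=o(t+X).
\end{equation}

Finally, test \eqref{zeq} with $Z_0$. For any fixed $\delta>0$, split $M$ according to whether $\rho<\delta$. Using \eqref{om} and $\int|z|\lesssim1$, we get
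\[
\Big|\int PZ_0\Big|\lesssim\int\omega|z|+\int\varphi|r|\lesssim\delta^\beta N+C_\delta t+o(e).
\]
Outside the ball in \eqref{core}, $Z_0\ge\frac m2\varphi$ and $P\ge-C$. Since $\int\varphi\lesssim t$, estimates \eqref{eX}--\eqref{core} yield
\[
X\lesssim C_\delta t+(\delta^\beta+o(1))X .
\]
For $\delta$ small this gives $X\lesssim t$, and \eqref{eX} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Fix $\Lambda\ge\Lambda_0$. We claim that every bubble is $\Lambda$-isolated if $\epsilon$ is small. Suppose that $\mu_i+d(x_i,x_j)<2\Lambda\mu_j$ for some $i\ne j$. By \eqref{basic},
\begin{equation}\label{tower}
\varepsilon_{ij}\gtrsim\Lambda^{2-n}t_i/t_j .
\end{equation}
As $\varepsilon_{ij}\le T$, every such pair has $\mu_i<\mu_j$. Choose the pair with $\mu_i$ smallest. Then $i$ is $\Lambda$-isolated, and Lemma \ref{iso} gives $\varepsilon_{ij}\lesssim t_i$. This contradicts \eqref{tower}, because $t_j=o(1)$. The claim follows.

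In the term of $\mathcal T$ with indices $(i,j)$, the factor $\mu_i^2\rho_i^{-2}$ is at most $\Lambda^{-2}$ outside $B(x_i,\Lambda\mu_i)$. Inside this ball, $\varphi_j$ is comparable to a constant, and
\[
\int_{B(x_i,\Lambda\mu_i)}\mu_i^2\rho_i^{-2}\varphi_i\lesssim\frac{\log\Lambda}{\Lambda^2}\int_{B(x_i,\Lambda\mu_i)}\varphi_i .
\]
Thus $\mathcal T\lesssim\Lambda^{-2}(\log\Lambda)B$.

By \eqref{der}, \eqref{near} and \eqref{cj2}, $I'(u)Z=O(\kappa_0S)+o(T)$. Now \eqref{dil} gives
\[
B=A+O\big(\kappa_0+\Lambda^{-2}\log\Lambda+o(1)\big)T .
\]
Choose $\Lambda$ large, and then $\kappa_0$ and $\epsilon$ small. By \eqref{AS} and \eqref{en}, $\Psi\ge\Gamma(b)+A/4$.
\end{proof}

\section{Proof of Theorems \ref{T2} and \ref{T3}}\label{s5}
Put $\Theta=S+\Gamma(b)$. Fix $\kappa>0$ with $\kappa<\min(\kappa_0/m,c_1/2)$, and a small $\eta>0$. For $0<\tau<\kappa\eta/2$ and configurations of $k$ bubbles, define
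\[
J=\Psi+\kappa\Theta,\qquad\N=\{(b,\xi):\ T+\Gamma(b)<\epsilon,\ |\Psi|<\tau,\ J<\kappa\eta\}.
\]
On $\N$ we have $\Theta<2\eta$, and \eqref{en} gives $B\lesssim\eta$. We take $\eta$, independent of $k$, so small that $T+\Gamma(b)\le\epsilon/2$ on $\N$.

We use a fixed metric on $\B$ and the metric $\sum_i\mu_i^{-2}(|dx_i|^2+d\mu_i^2)$ on configurations. The closure of $\N$ is then complete. All objects are invariant under permutations of the bubbles.

We shall prove the following statement.

\begin{Prop}\label{mm}
For every $\tau\in(0,\kappa\eta/2)$ there is $l\ge0$ such that the reduced energy for $l$ bubbles has a critical point with $0<\Psi\le\tau$.
\end{Prop}

Suppose that this fails for some $\tau$.

\subsection{Compactness and deformation}
\begin{lem}\label{PS}
Fix $k$ and $\delta>0$. Then $|\nabla\Psi|$ has a positive lower bound on $\N\cap\{\Psi\ge\delta/2\}$. Moreover, $|\nabla\Psi+\theta\kappa\nabla\Theta|$ has a positive lower bound on $\N\cap\{\Theta\ge\eta/4\}$, uniformly in $\theta\in[0,1]$.
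\end{lem}
\begin{proof}
Take a sequence in $\N$, indexed by $\nu$, along which $\nabla\Psi+\theta_\nu\kappa\nabla\Theta\to0$. After passing to a subsequence, $b$, $\theta_\nu$, the centers, the scales and the multipliers converge, and $w_\nu\rightharpoonup w$. Let $\xi'$ consist of the $l\le k$ bubbles whose scales have positive limits. We call the other bubbles vanishing.

The interaction of a vanishing bubble with a bubble of $\xi'$ tends to zero. Taking the maximum of \eqref{cj} over the vanishing bubbles, and using that $T$ is small, we see that their multipliers tend to zero.

The weak limit of $u_\nu$ is $u=v(b,\xi')+w$, with $w$ small and in the space $W$ of $(b,\xi')$. It satisfies \eqref{mult} for this configuration. By uniqueness, $w=w(b,\xi')$. Formula \eqref{der} passes to the limit for the bubbles of $\xi'$, so
\[
|\partial_j\Psi(b,\xi')|\le m\kappa t_j\le\kappa_0t_j .
\]
Clearly $\Theta$ also passes to the limit.

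By the Brezis--Lieb lemma, $u_\nu-u$ is a weakly null Palais--Smale sequence for $I$, and $I(u_\nu)-I(u)-I(u_\nu-u)\to0$. By Struwe's decomposition \cite{St,Ma}, $I(u_\nu-u)$ converges to a finite sum of energies of finite-energy solutions of $-\Delta U=f(U)$ in $\R^n$, obtained as weak limits of rescalings.

The negative part of $u_\nu-u$ is small in $L^{p+1}$. So the Sobolev inequality forces these solutions to be nonnegative, and each has energy $E$ by \cite{CGS}. Since $|\Psi|$ is small for both $\xi$ and $\xi'$, their number is $k-l$. Hence $\Psi(b,\xi')=\lim\Psi(b_\nu,\xi_\nu)$.

If $\theta_\nu=0$ and $\Psi\ge\delta/2$, then \eqref{crit} shows that $u$ solves \eqref{eq}. So $(b,\xi')$ is a critical point with $0<\Psi\le\tau$, contrary to our assumption. If $\Theta\ge\eta/4$, Proposition \ref{key} gives $\Psi(b,\xi')\ge c_1\eta/4>\tau$, again a contradiction.
\end{proof}

\begin{lem}\label{flow}
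For every $k$ and $\delta>0$ there is a continuous permutation-equivariant semiflow $\phi_s$ on $\N$ that does not increase $\Psi$ and satisfies $\Psi\circ\phi_{s_0}\le\delta$ on $\N$ for some $s_0$.
\end{lem}
\begin{proof}
At a point with $\Theta>\eta/4$, take the element of least norm on the segment $[\nabla\Psi,\nabla J]$. By Lemma \ref{PS}, its negative, normalized, decreases both $\Psi$ and $J$ at a uniform rate. At a point with $\Theta<\eta/3$ and $\Psi>\delta/2$, take $-\nabla\Psi/|\nabla\Psi|$. Near the remaining points, where $\Theta<\eta/3$ and $\Psi<\delta$, take zero.

Patch these vectors by a partition of unity and average over permutations. Then multiply by a cutoff that vanishes for $\Psi\le-\tau/2$ and equals one for $\Psi\ge0$. We obtain a bounded, locally Lipschitz field. It never increases $\Psi$, it decreases $\Psi$ at a uniform rate where $\Psi\ge\delta$, and it does not increase $J$ where $\Theta\ge\eta/3$.

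Near $\{J=\kappa\eta\}$ we have $\Theta>\eta/3$, because $\Psi<\tau<\kappa\eta/2$. So trajectories stay in $\N$. By completeness they exist for all positive times.
\end{proof}

\subsection{Two linked families}
Choose a smooth triangulation of $M$ and a piecewise linear map $\pi:M\to\R^{n-1}$ of rank $n-1$ on every $n$-simplex. A generic choice of the values at the vertices has this property. Each fiber consists of a bounded number of segments, so it can be covered by $C/r$ sets of diameter $r$, for $0<r\le1$. Inside one simplex we fix coordinates $y\in\R^n$ on a neighborhood $\mathcal U$ of a point, in which $\pi(y)=(y_1,\dots,y_{n-1})$ up to a constant.

\medskip\noindent\emph{The test family.}
Fix $b_0\in\Y$. For $x\in M^k$ and $t>0$, let $\iota(x,t)$ be the point with base $b_0$, centers $x_i$, and all $t_i=t$. Put $t_+=\tau/(C_1k)$. If $C_1$ is large, \eqref{en} shows the following for $t\le t_+$:
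\begin{equation}\label{test}
T<\epsilon\ \text{ and }\ \Psi\ge0\quad\Longrightarrow\quad B\le\tau,\quad \Psi\le Ckt\le\tau/2,\quad\iota(x,t)\in\N .
\end{equation}

Suppose that all the $x_i$ lie on one fiber of $\pi$. For $C/k\le r\le1$, the Cauchy--Schwarz inequality shows that at least $ck^2r$ pairs $i\ne j$ satisfy $d(x_i,x_j)\le r$. Sum over dyadic $r\ge\max(\mu,C/k)$, and use \eqref{basic} and $n\ge3$. At $t=t_+$ we get, for $k$ large,
\begin{equation}\label{top}
B\gtrsim t_+^2k^2\log k=C_1^{-2}\tau^2\log k .
\end{equation}
We fix $k=2^N$ so large that this forces $B>\tau$.

\medskip\noindent\emph{The barrier.}
Label the bubbles by the leaves $i\in\{\pm1\}^N$ of a binary tree. Attach a unit vector $\theta_\nu\in S^{n-1}$ to each of the $k-1$ interior vertices $\nu$, and put
\[
z_i(\theta)=r_0\sum_{j=0}^{N-1}4^{-j}\,i_{j+1}\,\theta_{(i_1,\dots,i_j)}\in\mathcal U,
\]
with $r_0$ small. The points $z_i(\theta)$ are distinct and their sum is zero. The map $\theta\mapsto z(\theta)$ is the restriction of an injective linear map.

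The automorphism group $\mathcal G$ of the tree has order $2^{k-1}$. It acts on $\Sigma=(S^{n-1})^{k-1}$ by permuting the $\theta_\nu$ and changing their signs, in such a way that $z$ is equivariant. This action is free, because the $z_i$ are distinct.

Call $(b,\xi)$ a barrier point if $x=z(\theta)$ for some $\theta\in\Sigma$ and $\max_it_i=t_0$. At such a point $B\le C_kt_0S$. Fix $t_0<t_+$ small. By \eqref{AS} and \eqref{en}, there is $\delta>0$ such that
\begin{equation}\label{bar}
\Psi\ge2\delta\quad\text{at every barrier point of }\N .
\end{equation}
Finally, choose $t_-\in(0,t_0)$ with $Ckt_-<\delta$, where $C$ is the constant in \eqref{test}.

\subsection{The count modulo two}
\begin{proof}[Proof of Proposition \ref{mm}]
Let
\[
\mathcal O=\{(x,t)\in M^k\times(t_-,t_+):\ \iota(x,t)\in\N\}.
\]
Write $x_i^s$ and $t_i^s$ for the parameters of $\phi_s(\iota(x,t))$. On the open subset of $\mathcal O\times\Sigma\times[0,s_0]$ where all $x_i^s\in\mathcal U$, define
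\[
\mathcal F_s(x,t,\theta)=\Big(\big[(\pi(x_i))_i\big],\ (x_i^s-z_i(\theta))_i,\ \max_it_i^s-t_0\Big).
\]
The bracket denotes the class in $(\R^{n-1})^k$ modulo the diagonal. Both $\mathcal O\times\Sigma$ and the target have dimension $nk+1+(n-1)(k-1)$. The map is $\mathcal G$-equivariant and the action on $\mathcal O\times\Sigma$ is free. So $\mathcal F_s$ defines a homotopy of continuous sections of a vector bundle over the quotient, whose rank equals the dimension of the base.

The zero set of this homotopy is compact. Indeed, at a zero, \eqref{bar} and the monotonicity of $\Psi$ give $\Psi(\iota(x,t))\ge2\delta$, and the $x_i$ lie on one fiber. By \eqref{test}, \eqref{top} and the choice of $t_-$, these conditions define a compact subset of $\mathcal O$. Moreover, $x^s$ lies in the compact set $z(\Sigma)\subset\mathcal U^k$. Therefore the number of zeros modulo two is the same for $s=0$ and $s=s_0$.

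For $s=s_0$ there are no zeros, by Lemma \ref{flow} and \eqref{bar}.

For $s=0$, the equations say that $t=t_0$, that $x=z(\theta)$, and that the first $n-1$ coordinates of $z_i(\theta)$ do not depend on $i$. Since $\sum_iz_i=0$, these coordinates vanish. By injectivity, each $\theta_\nu$ is $\pm(0,\dots,0,1)$. The resulting $2^{k-1}$ points lie in $\mathcal O\times\Sigma$ by \eqref{test}, and they form one orbit of $\mathcal G$. Near each of them, the first $n-1$ components of the $\theta_\nu$ are coordinates on $\Sigma$, and $\mathcal F_0$ is a local diffeomorphism. So the count is one, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T2} and \ref{T3}]
Apply Proposition \ref{mm} with $\tau=\tau_j\to0$. We obtain solutions $u_j$ with
\[
I(u_j)=c_0+l_jE+\delta_j,\qquad0<\delta_j\le\tau_j .
\]
Proposition \ref{key} gives $S+\Gamma(b)\to0$. Then \eqref{en} gives $T\to0$, so $\|w\|\to0$.

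If $l_j=0$, then $w=0$ and $\delta_j$ is a small positive critical value of $\Gamma$. This is impossible for large $j$. So $l_j\ge1$, and $u_j\gtrsim\mu_1^{-m}\to\infty$ on the set $C_1$. On the other hand,
\[
\int u_j\le CS+C\|w\|-\int b<0 .
\]
Thus $u_j$ changes sign.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{s6}
The round sphere is covered by \cite{Di}. Manifolds of dimension $n\ge11$ that are not locally conformally flat are covered by \cite{AH}. By Theorem \ref{T2}, it remains to treat the case
\begin{equation}\label{fail}
n=10,\qquad\alpha_nb(x)\le\mathfrak w(x)\quad\text{for some }b\in\Y\text{ and }x\in M .
\end{equation}
The competition between these two quantities in dimension ten appears in \cite{PV1}. We show that in case \eqref{fail} minimization works, even when equality holds. The decisive term comes from the region where the bubble and $b$ are comparable, as for the Brezis--Nirenberg problem in dimension six \cite{PiV}.

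Let
\[
\mathcal M=\{u:\ u^\pm\ne0,\ I'(u)u^\pm=0\},\qquad c_*=\inf_{\mathcal M}I .
\]
The next criterion goes back to Cerami, Solimini and Struwe \cite{CSS}.

\begin{lem}\label{nodal}
If $c_*<c_0+E$, then \eqref{eq} has a sign-changing solution.
\end{lem}
\begin{proof}
Let $Y(u)=\|u\|^2/\|u\|_{p+1}^2$, and let $Y_n=(nE)^{2/n}$ be the Euclidean Sobolev constant. Then $nc_*$ is the infimum of $Y(u^+)^{n/2}+Y(u^-)^{n/2}$ over sign-changing $u$. Take a minimizing sequence with $\|u_\nu^\pm\|_{p+1}=1$, $u_\nu\rightharpoonup u$ and $Y(u_\nu^\pm)\to Y_\pm$. Each $Y_\pm^{n/2}$ is at least $nc_0$, so $Y_\pm<Y_n$.

Put $s_\pm=\int(u^\pm)^{p+1}$. The Brezis--Lieb lemma and the sharp Sobolev inequality give
\[
Y_\pm\ge\|u^\pm\|^2+Y_n(1-s_\pm)^{2/(p+1)} .
\]
Hence $s_\pm>0$ and
\[
\|u^\pm\|^2\le Y_\pm\big(1-(1-s_\pm)^{2/(p+1)}\big)\le Y_\pm s_\pm^{2/(p+1)} .
\]
So $c_*$ is attained. A minimizer of $I$ on $\mathcal M$ is a critical point of $I$, by the deformation argument of \cite[Proposition~3.1]{BWW}.
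\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Assume \eqref{fail}, and let $\varphi=\varphi_{x,\mu}$, so that $t=\mu^4$. Since $Lb=b^p$,
\[
I(\varphi-b)=I(\varphi)+c_0+\int\varphi^pb-\int b^{p+1}H(\varphi/b),
\]
where
\[
H(s)=\frac{|s-1|^{p+1}-s^{p+1}-1}{p+1}+s^p+s .
\]
By convexity, $H(s)\ge s-\frac1{p+1}$ for $s\ge1$, and $H(s)\ge s^p-\frac{s^{p+1}}{p+1}$ for $s\le1$. So $H>0$ on $(0,\infty)$. The set $\{c\le\varphi/b\le C\}$ contains an annulus of radius comparable to $\mu^{1/2}$, for suitable fixed $c$ and $C$. Therefore the last integral is at least $c\mu^5$.

In the normal coordinates of $g_x$, the linear term of $b/\Lambda_x$ is odd. Together with $\int\omega=O(\mu^6)$, this gives
\[
\int\varphi^pb=\alpha_nb(x)t+O(\mu^6|\log\mu|).
\]
By Lemma \ref{one} and \eqref{fail},
\[
I(\varphi-b)\le c_0+E-c\mu^5+O(\mu^6|\log\mu|).
\]

Consider $\Xi(s_1,s_2)=I(s_1\varphi-s_2b)$. By \eqref{res}, \eqref{om} and \eqref{R}, $\nabla\Xi(1,1)=O(t)$. As $\mu\to0$, $\Xi$ converges in $C^2$ near $(1,1)$ to a function with negative definite Hessian. Hence, on a fixed small square around $(1,1)$,
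\[
\Xi\le\Xi(1,1)+O(\mu^8)<c_0+E
\]
for $\mu$ small.

On this square, the positive and negative parts of $s_1\varphi-s_2b$ are $s_1\varphi+o(1)$ and $s_2b+o(1)$ in $H^1$. By Miranda's theorem, $s_1\varphi-s_2b\in\mathcal M$ for some point of the square. Thus $c_*<c_0+E$, and Lemma \ref{nodal} completes the proof.
\end{proof}

\end{document}
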